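# Hilbert's tenth problem for Aut(Fₙ) and Out(Fₙ)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that solvability of equations is undecidable in $\mathrm{Aut}(F_n)$ and $\mathrm{Out}(F_n)$ for every $n\ge4$, and also in their finite-index and Torelli subgroups. Moreover, a relation on $\mathrm{Aut}(F_{n-2})$ is Diophantine in either group exactly when it is recursively enumerable. For every $n\ge3$, both groups are unstable and their elementary theories are computably equivalent to true arithmetic.

## 1. Introduction

A subset of $G^k$ is *Diophantine* in a group $G$ if it is a projection of the solution set of a finite system of equations with coefficients in $G$. The *Diophantine problem* asks for an algorithm deciding whether such a system has a solution.

### Previous results

The Diophantine problem is decidable in free groups (Makanin [Mak]) and in hyperbolic groups (Dahmani–Guirardel [DG]), hence in $\mathrm{Out}(F_2)=\mathrm{GL}_2(\mathbb Z)$. The conjugacy problem, a special case, is decidable in $\mathrm{Out}(F_3)$ [DFMT]. Free groups are stable (Sela [Se]). Curve graphs [DKN] and the free factor complex of rank 2 [MT] are $\omega$-stable.

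On the negative side, Tolstykh [To] interpreted second-order logic in the automorphism group of a free group of *infinite* rank. In finite rank, the known undecidability results concern specially chosen subgroups or extensions:

- There are subgroups with undecidable membership or orbit problem [Mi, BMV].
- Gray and Levine [GL] used left and right transvections to build a group $F_3\rtimes F_2$ with undecidable Diophantine problem.
- Ciobanu, Gray and Levine [CGL] proved undecidability in certain free-by-cyclic groups when abelianisation constraints are added.

These results do not determine what happens for equations in the ambient group. For example, $F_2\times F_2$ has undecidable membership problem, yet it is stable and has decidable Diophantine problem. To my knowledge, the decidability of both the Diophantine problem and the elementary theory of $\mathrm{Aut}(F_n)$ and $\mathrm{Out}(F_n)$ was open for every finite $n\ge3$.

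### New results

Throughout, $F=F_n$ with $n\ge3$, and $\Gamma$ is $\mathrm{Aut}(F)$ or $\mathrm{Out}(F)$. We consider subgroups $G\le\Gamma$ satisfying the following condition.

> $(*)$ For some term $N$ of the lower central series of $F$, the group $G$ contains a finite-index subgroup of the image in $\Gamma$ of $\ker(\mathrm{Aut}(F)\to\mathrm{Aut}(F/N))$.

Taking $N=F$ gives $\Gamma$ and all its finite-index subgroups. Other examples are the Torelli subgroup and all terms of the Andreadakis–Johnson filtration.

**Theorem A.** *Let $n\ge4$ and let $G\le\Gamma$ satisfy $(*)$. There is an element $t\in G$ of infinite order such that $\{(t^l,t^m,t^{lm}):l,m\in\mathbb Z\}$ is Diophantine in $G$. There is a fixed finite system $\Sigma(y,\bar x)$ such that no algorithm decides, given $m$, whether $\Sigma(t^m,\bar x)$ has a solution in $G$.*

**Theorem B.** *Let $n\ge3$ and let $G$ have finite index in $\Gamma$. A copy of the ring $\mathbb Z$ is definable in $G$ with parameters, so $G$ is unstable. The theory of $G$ in the language of groups, without parameters, is many-one equivalent to $\mathrm{Th}(\mathbb Z,+,\cdot)$, and hence undecidable.*

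The third result is an analogue of the full Davis–Putnam–Robinson–Matiyasevich theorem. Embed $\mathrm{Aut}(F_{n-2})$ in $\Gamma$ by letting it fix the last two basis elements.

**Theorem C.** *Let $n\ge4$. A subset of $\mathrm{Aut}(F_{n-2})^k$ is Diophantine in $\Gamma$ if and only if it is recursively enumerable.*

**Corollary D.** *In Theorem C, and in Theorem A for $G=\Gamma$, each system can be replaced by a single equation.*

I do not settle the Diophantine problem for $n=3$, or either question for $\mathrm{Aut}(F_2)$.

### The method

The method is related to the analysis by Mohammadi Khangheshlaghi and Tent [MT, §§3, 8] of a free factor $\langle b\rangle$ of $F_2$. It contains two observations.

1. The complements $b^mab^k$ form a grid with two parallel classes of *lines*, and these lines make conjugation by a complement definable.
2. The conjugates of $\langle b\rangle$ form a tree with *parallel* and *orthogonal* turns, and orthogonal turns are rigid.

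We extend the lines of the first observation to free factors of corank one in higher rank; the second observation has an analogue in §3. The lines become the orbits of the groups of left and right transvections, and each of these groups is used to define the other by equations (§2). This makes a semidirect product $A\rtimes T$, with $A$ free, Diophantine together with its projection to $T$. Rigid turns in the tree of conjugates then control solutions of equations in $A\rtimes T$. Projecting the solutions gives membership in cyclic subgroups of $T$ (§3), and then in all finitely generated subgroups (§5).

The passage from cyclic membership to multiplication adapts an idea of Büchi and Senger [BS], also used in [CG, GL]. Commuting groups of transvections are a familiar tool in rigidity theorems such as [HW]. Section 5 adapts Artin's characterisation of braids [Ar] and Merzlyakov's method of formal solutions [Me].

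## 2. Transvection groups are Diophantine

Fix a basis of $F$ and call its elements *letters*. Automorphisms compose as functions, and $\mathrm{ad}_g(x)=gxg^{-1}$. We use the same symbol for an automorphism and its image in $\Gamma$.

For a letter $z$, let $A_z$ be the subgroup generated by the other letters. For $w\in A_z$, define automorphisms fixing $A_z$ pointwise by
$$\rho_{z,w}(z)=zw,\qquad \lambda_{z,w}(z)=w^{-1}z .$$
The maps $w\mapsto\rho_{z,w}$ and $w\mapsto\lambda_{z,w}$ are injective homomorphisms $A_z\to\Gamma$. Their images $R_z$ and $L_z$ commute.

**Lemma 2.1.** *If $\phi\in\mathrm{Aut}(F)$ and $\phi(A_z)=A_z$, then $\phi(z)\in A_z z^{\pm1}A_z$.*

*Proof.* This is standard. Write $\phi(z)=uyv$, where $u,v\in A_z$ and the reduced word $y$ begins and ends with $z^{\pm1}$. Then $F=A_z*\langle y\rangle$. Every nonzero power of $y$ begins and ends with $z^{\pm1}$, and has at least as many occurrences of $z^{\pm1}$ as $y$. So there is no cancellation between the factors of a normal form in $A_z*\langle y\rangle$. Writing $z$ in normal form shows that $y=z^{\pm1}$. ∎

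**Proposition 2.2.** *Let $G$ satisfy $(*)$ and let $z$ be a letter. There is a finite set $W\subset A_z$ such that*
$$S=\{\lambda_{z,w},\ \mathrm{ad}_w: w\in W\}$$
*is contained in $G$ and has centraliser $R_z$ in $\Gamma$. The same holds with left and right transvections exchanged.*

*Proof.* Drop $z$ from the subscripts. The subgroup $N$ is fully invariant, and $F$ has an injective endomorphism with image in $A$. Hence $N\cap A$ is a nontrivial normal subgroup of $A$, and contains non-commuting elements $p_1,p_2$.

Let $W$ consist of the $e$-th powers of the elements $p_j$ and $xp_jx^{-1}$, where $j=1,2$ and $x$ runs over the letters of $A$. By $(*)$ we can choose $e\ge1$ so that $S\subset G$. Clearly $R$ centralises $S$.

An automorphism $\phi$ that fixes $W$ pointwise fixes $A$ pointwise. Indeed, $x^{-1}\phi(x)$ commutes with both $p_1^e$ and $p_2^e$, so it is trivial.

*Step 1: if $\phi(A)=A$ and $\phi$ commutes in $\mathrm{Aut}(F)$ with $\lambda_w$ for all $w\in W$, then $\phi\in\mathrm{ad}_uR$ for some $u\in A$.*

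Write $\phi(z)=uz^\epsilon v$ by Lemma 2.1. Evaluating $\phi\lambda_w=\lambda_w\phi$ at $z$ gives
$$\phi(w)^{-1}uz^\epsilon v=u(w^{-1}z)^\epsilon v .$$
This forces $\epsilon=1$ and $\phi(w)=uwu^{-1}$. Thus $\mathrm{ad}_u^{-1}\phi$ fixes $A$ pointwise and sends $z$ to $zvu$, so it lies in $R$.

This settles the case $\Gamma=\mathrm{Aut}(F)$. An automorphism commuting with $S$ fixes $W$ pointwise, hence fixes $A$ pointwise, so Step 1 applies with $u=1$.

*Step 2: a conjugacy class of $F$ is fixed by all $\lambda_w$, $w\in W$, if and only if it meets $A$.*

Classes meeting $A$ are fixed. Any other class has a cyclically reduced representative
$$z^{\epsilon_1}a_1\cdots z^{\epsilon_r}a_r\qquad(r\ge1,\ a_i\in A),$$
unique up to cyclic permutation. Here $a_i\neq1$ whenever $\epsilon_{i+1}=-\epsilon_i$, with indices modulo $r$. Applying $\lambda_w^m$ gives a representative of the same form, with $a_i$ replaced by
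$$a_iw^{-m},\qquad w^ma_i,\qquad w^ma_iw^{-m},\qquad a_i$$
according as $(\epsilon_i,\epsilon_{i+1})$ is $(+,+)$, $(-,-)$, $(-,+)$ or $(+,-)$.

If the class is fixed, these elements lie in $\{a_1,\dots,a_r\}$ for all $m$. So the first two cases do not occur, and some index $i$ has type $(-,+)$. For this index, $a_i\ne1$ commutes with a nonzero power of each of $p_1,p_2$. This is impossible.

*Step 3: the case $\Gamma=\mathrm{Out}(F)$.*

Suppose that the outer class of $\phi$ centralises $S$. By Step 2, every element of $\phi(A)$ is conjugate into $A$. A finitely generated group of elliptic tree automorphisms has a fixed point. Applying this to the Bass–Serre tree of $F$ as an HNN extension of $A$, we may choose the representative $\phi$ so that $\phi(A)\le A$. By Kurosh's theorem $\phi(A)$ is a free factor of $A$. The ranks agree, so $\phi(A)=A$.

For $w\in W$, the automorphisms $\phi\lambda_w$ and $\lambda_w\phi$ agree on $A$ and differ by an inner automorphism. Since $A$ has trivial centraliser in $F$, they are equal. Step 1 now shows that the outer class of $\phi$ lies in $R$.

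Replacing $z$ by $z^{-1}$ gives the last assertion. ∎

**Corollary 2.3.** *If $G$ satisfies $(*)$, then $R_z\cap G$, $L_z\cap G$ and each of their cyclic subgroups are Diophantine in $G$.*

*Proof.* The first two groups are centralisers of finite subsets of $G$. They are free, so the centraliser $C$ of an element $s\ne1$ in one of them is infinite cyclic. It is also Diophantine. Finally, $\langle s\rangle=\{y^k:y\in C\}$ for some $k$. ∎

## 3. Rigid turns and cyclic subgroups

Let $c,d$ be the last two letters, and write
$$F=A*\langle d\rangle,\qquad A=B*\langle c\rangle,\qquad B=F_{n-2}.$$
Let $a$ be a letter of $B$, and let $b$ be a second one when $n\ge4$. For $p,q\in B$ put $\tau_{p,q}=\lambda_{c,p}\rho_{c,q}$. This automorphism sends $c$ to $p^{-1}cq$ and fixes the other letters. The $\tau_{p,q}$ form a group $T\cong B\times B$.

For $\theta\in T$ we have $\theta\rho_{d,x}\theta^{-1}=\rho_{d,\theta(x)}$. Therefore
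$$E=R_dT\cong A\rtimes T .$$
We abbreviate $\rho_{d,x}\theta$ to $x\theta$, and write $\pi:E\to T$ for the projection.

The group $E$ embeds in $\mathrm{Out}(F)$. Indeed, if $\rho_{d,x}\theta=\mathrm{ad}_g$, then $g$ normalises $A$, so $g\in A$. The equality $dx=gdg^{-1}$ then gives $g=1$. Thus $E\le\Gamma$ in both cases.

Let $X$ be the Bass–Serre tree with vertices $xB$, $x\in A$, and a directed edge from $xB$ to $xcB$ for each $x\in A$. Put $o=B$. When $B$ is cyclic, this is the tree of conjugates in [MT]. The formula
$$(x\theta)\cdot yB=x\theta(y)B$$
defines an action of $E$ on $X$ preserving the directions of edges. The subgroup $T$ fixes $o$, and $A$ acts freely on edges.

A *segment* is a geodesic with a chosen initial vertex. Suppose that $x^{-1}y$ has reduced form $b_0c^{\epsilon_1}b_1\cdots c^{\epsilon_r}b_r$ with $b_i\in B$. Then $[xo,yo]$ has $r$ edges, and the *signs* $\epsilon_i$ record their directions. A *turn* is a segment with two edges. The $i$-th turn of $[xo,yo]$ has *label* $c^{\epsilon_i}b_ic^{\epsilon_{i+1}}$.

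Labels are invariant under $A$. The element $x\tau_{p,q}$ changes them as follows:
$$
\begin{aligned}
c\,y\,c&\mapsto c\,(qyp^{-1})\,c, &\qquad c^{-1}y\,c^{-1}&\mapsto c^{-1}(pyq^{-1})\,c^{-1},\\
c\,y\,c^{-1}&\mapsto c\,(qyq^{-1})\,c^{-1}, & c^{-1}y\,c&\mapsto c^{-1}(pyp^{-1})\,c .
\end{aligned}\tag{1}
$$
The turns with equal signs correspond to the orthogonal pairs of [MT].

Call a subgroup $T_0\le T$ *separated* if $p$ and $q$ are non-conjugate in $B$ whenever $1\ne\tau_{p,q}\in T_0$. If $T_0$ is separated, then (1) shows that an element of $A\rtimes T_0$ fixing a turn with equal signs lies in $A$. It is therefore trivial.

**Proposition 3.1.** *Let $T_0$ be separated, let $1\ne u\in B$, and put $w=cuc^{-2}uc$. For every $\phi\in T_0$, the centraliser of $w\phi$ in $A\rtimes T_0$ is $\langle w\phi\rangle$.*

*Proof.* Put $g=w\phi$. The segment $[o,go]=[o,wo]$ has signs $+--+$, and so do all its translates under powers of $g$. Consecutive translates meet with signs $++$, so they do not backtrack. Their union is the axis of $g$, along which $g$ translates by $4$.

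An element $h$ commuting with $g$ acts on this axis as a translation, by $m$ say. It preserves the sequence of signs, whose least period is $4$. Thus $4\mid m$, and $hg^{-m/4}$ fixes the axis pointwise. The axis contains a turn with equal signs, so $h=g^{m/4}$. ∎

**Corollary 3.2.** *Suppose in addition that $G$ satisfies $(*)$ and contains $T_0$ and $\rho_{d,w}$. For $\theta,\phi\in T_0$,*
$$\theta\in\langle\phi\rangle\iff \exists\,r\in R_d\cap G:\ \ [\,r\theta,\ \rho_{d,w}\phi\,]=1. \tag{2}$$
*The right side is a Diophantine condition in $G$.*

*Proof.* If $\theta=\phi^k$, take $r=(\rho_{d,w}\phi)^k\phi^{-k}$. For the converse, apply Proposition 3.1 and then $\pi$. The last assertion follows from Corollary 2.3. ∎

## 4. Proofs of Theorems A and B

*Proof of Theorem A.* As in Proposition 2.2, the group $N\cap\langle a,b\rangle$ is non-abelian. Let $u\ne1$ be a commutator of two of its elements. Then $u$ is conjugate to a word $a^{i_1}b^{j_1}\cdots a^{i_r}b^{j_r}$ with $r\ge1$ and all exponents nonzero. Let $v\in N$ be obtained from $u$ by substituting $a^2,b^2$ for $a,b$.

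The largest absolute value of an exponent in such a cyclic word is a conjugacy invariant, and is unchanged by taking nonzero powers. It is twice as large for $v$ as for $u$. Hence no nontrivial power of $u$ is conjugate to a power of $v$.

By $(*)$, after replacing $u$ and $v$ by positive powers, $G$ contains
$$s=\rho_{c,u},\qquad t=\lambda_{c,v},\qquad \rho_{d,cuc^{-1}},\qquad \rho_{d,c^{-1}uc}.$$
The product of the last two elements is $\rho_{d,w}$, where $w=cuc^{-2}uc$. The group $T_0=\langle s,t\rangle\cong\mathbb Z^2$ is separated. So Corollary 3.2 applies, and $\langle s\rangle$ and $\langle t\rangle$ are Diophantine by Corollary 2.3.

For $x,y,z\in\langle t\rangle$, consider the Diophantine condition
$$\exists\,\sigma\in\langle s\rangle:\qquad \sigma x\in\langle st\rangle\quad\text{and}\quad \sigma z\in\langle sy\rangle .$$
Let $x=t^l$ and $y=t^m$. The first membership says that $\sigma=s^l$. The second then says that $z=t^{lm}$. This proves the first assertion.

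Addition of exponents is the group operation. Every polynomial equation over $\mathbb Z$ therefore translates into a system of equations over $G$. By the Davis–Putnam–Robinson–Matiyasevich theorem [Mat], every recursively enumerable set $D\subset\mathbb Z$ is a projection of the set of integer zeros of a polynomial. Hence $\{t^m:m\in D\}$ is Diophantine in $G$. A non-recursive $D$ gives the required system $\Sigma$. ∎

*Proof of Theorem B.* Choose $u=a^e$, with $e\geq1$, so that $G$ contains $s=\rho_{c,u}$, $\rho_{d,cuc^{-1}}$ and $\rho_{d,c^{-1}uc}$. The group $T_0=\langle s\rangle$ is separated. By Corollaries 2.3 and 3.2, the structure $(\mathbb Z,+,1,\mid)$ is definable on $\langle s\rangle$.

Multiplication is definable in this structure by a classical argument (see [Ro]). The relation $y=\pm x(x+1)$ is defined by
$$\forall z\,\big(y\mid z\ \leftrightarrow\ (x\mid z\ \wedge\ x+1\mid z)\big).$$
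Next, $y=x^2$ holds exactly when $y+x=\pm x(x+1)$ and $y-x=\pm x(x-1)$, with independent signs. Finally, $2xy=(x+y)^2-x^2-y^2$. So the ring $\mathbb Z$ is definable in $G$ by formulas with a finite tuple $\bar p_0$ of parameters, and its addition is the group operation.

To remove the parameters, let $\mathrm{Good}(\bar p)$ be the first-order statement that these formulas, with parameters $\bar p$, define an integral domain $D$ such that:

- the additive group of $D$ is a subgroup of $G$;
- $2\ne0$ in $D$, and $|D/2D|=2$.

The tuple $\bar p_0$ is good. Abelian subgroups of $\mathrm{Out}(F)$ are finitely generated [BFH], and hence so are those of $\mathrm{Aut}(F)$. Thus for any good tuple, $D$ has finitely generated additive group. If $D$ had positive characteristic, it would be a finite field with $2D=D$. So its additive group is $\mathbb Z^r$. The condition $|D/2D|=2$ gives $r=1$, and therefore $D\cong\mathbb Z$ as a ring.

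A sentence $\psi$ of arithmetic is consequently true if and only if $G$ satisfies
$$\exists\bar p\,\big(\mathrm{Good}(\bar p)\wedge\text{“}D\models\psi\text{”}\big).$$
Conversely, $G$ is finitely generated and has solvable word problem. It is therefore interpretable in arithmetic, which gives the reverse reduction. ∎

## 5. Subgroup membership is Diophantine

From now on $n\ge4$, and "Diophantine" means Diophantine in $\Gamma$.

Let $\iota$ invert $d$ and fix the other letters. For $q\in A_c=B*\langle d\rangle$ we have $\iota\rho_{c,q}\iota^{-1}=\rho_{c,\iota(q)}$. So the centraliser of $\iota$ in $R_c$ is $\{\rho_{c,q}:q\in B\}$, and likewise for $L_c$. By Corollary 2.3, both direct factors of $T$ are Diophantine. Hence so are $T$ and $E=R_dT$.

We study the equation
$$(y_0g_0y_0^{-1})(y_1g_1y_1^{-1})\cdots(y_kg_ky_k^{-1})=g_0g_1\cdots g_k \tag{3}$$
in the unknowns $y_0,\dots,y_k$. We begin with the case where the coefficients are free generators.

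**Lemma 5.1.** *Let $H$ be free on $\gamma_0,\dots,\gamma_k$, let $K=E*H$, and take $g_i=\gamma_i$ in (3).*

1. *Every solution in $K$ lies in $H$.*
2. *For every $f\in\langle\gamma_1,\dots,\gamma_k\rangle$, there is a solution in $H$ with $y_0\equiv f$ modulo the normal closure of $\gamma_0$.*

*Proof.* (1) Put $x_i=y_i\gamma_iy_i^{-1}$ and $H'=\langle x_0,\dots,x_k\rangle$. Let $\partial_j:K\to\mathbb ZK$ be the Fox derivation determined by
$$\partial_j(xy)=\partial_jx+x\,\partial_jy,\qquad \partial_j|_E=0,\qquad \partial_j\gamma_j=1,\qquad \partial_j\gamma_i=0\ \ (i\neq j).$$
Then $\partial_jx_i=(1-x_i)\,\partial_jy_i+y_i\,\partial_j\gamma_i$.

Apply $\partial_j$ to (3) and project to the free abelian group on the cosets $H'\backslash K$. This projection is unchanged by left multiplication by $H'$, so we obtain
$$H'y_j=H'\gamma_0\cdots\gamma_{j-1}.$$
By induction on $j$, both $y_j$ and $\gamma_j=y_j^{-1}x_jy_j$ belong to $H'$. Thus $H\le H'$, and $H$ is a free factor of $H'$ by Kurosh's theorem. Since $H'$ is generated by $k+1$ elements, Grushko's theorem gives $H'=H$.

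(2) Let $\bar H=H/\langle\!\langle\gamma_0\rangle\!\rangle$. Consider the group of automorphisms $\beta$ of $H$ that send each $\gamma_i$ to a conjugate $y_i\gamma_iy_i^{-1}$, fix $\gamma_0\cdots\gamma_k$, and induce the identity on $\bar H$. Each such $\beta$ gives a solution of (3). The image $\bar y_0(\beta)\in\bar H$ is well defined, and $\bar y_0(\beta\beta')=\bar y_0(\beta')\bar y_0(\beta)$. So these images form a subgroup of $\bar H$.

For $1\le j\le k$, put $P=\gamma_1\cdots\gamma_j$ and define
$$\beta(\gamma_0)=(\gamma_0P)\gamma_0(\gamma_0P)^{-1},\qquad \beta(\gamma_i)=\gamma_0\gamma_i\gamma_0^{-1}\ \ (1\le i\le j),$$
with the other generators fixed. This is an automorphism: first conjugate $\gamma_0$ by $P$, then conjugate $\gamma_0,\dots,\gamma_j$ by $\gamma_0$. It fixes $\gamma_0P$, so it belongs to our group, and $\bar y_0(\beta)=P$. These elements $P$ generate $\bar H$. ∎

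The next proposition transfers part (1) to $E$. The words $w_i$ in it do not depend on the $\phi_i$.

**Proposition 5.2.** *For each $k$ there are $w_0,\dots,w_k\in A$ with the following property. If $\phi_0,\dots,\phi_k\in T$ and $g_i=w_i\phi_i$, then every solution of (3) in $E$ lies in $\langle g_0,\dots,g_k\rangle$.*

*Proof.* **Markers.** Give a turn of $X$ with equal signs *weight* $0$. Give a turn labelled $c^{\pm1}yc^{\mp1}$ weight equal to the cyclically reduced length of $y$. Weight is invariant under reversal and, by (1), under $E$.

For $j\ge1$ put
$$m_j=c\,a^jc^{-1}a^jc\,b^jc^{-1}b^jc,\qquad \sigma_j=[o,m_jo].$$
All four turns of $\sigma_j$ have weight $j$. Its signs are $+-+-+$, while those of its reverse are $-+-+-$.

If $x\tau_{p,q}$ fixes $\sigma_j$ pointwise, then by (1) each of $p,q$ commutes with both $a^j$ and $b^j$. So $p=q=1$, and then $x=1$. It follows that if a segment equals $e\sigma_j$ or its reverse, with $e\in E$, then the segment determines $j$, $e$, and which of the two cases holds.

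**Choice of the words.** By adding unknowns, rewrite (3) as a system of $M$ equations of the form $xy=z$, where each of $x,y,z$ is an unknown or one of the symbols $g_i$. (The identity is specified by $xx=x$, and inverses can then be specified too.) This rewriting is valid in every group, and $M$ depends only on $k$.

Choose disjoint sets $J_0,\dots,J_k$, each consisting of $3M+1$ positive integers. Let $w_i=\prod_{j\in J_i}m_j$, in increasing order.

Now fix the $\phi_i$ and a solution of the system in $E$. For each equation $xy=z$, consider the geodesic triangle with vertices $o,xo,zo$. Each of its three sides has at most one turn whose middle vertex is the median of the triangle. Altogether at most $3M$ weights occur at these turns. For each $i$, choose $j_i\in J_i$ different from all of them.

**Lifting the solution.** Let $K$ be the free product of $E$ with the free group on $\delta_0,\dots,\delta_k$. For vertices $P,Q$ of $X$, define $\omega(P,Q)\in K$ by listing the five-edge subsegments of $[P,Q]$ in order and multiplying their contributions:

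- a subsegment equal to $e\sigma_{j_i}$ contributes $e\delta_ie^{-1}$;
- a subsegment equal to the reverse of $e\sigma_{j_i}$ contributes $e\delta_i^{-1}e^{-1}$;
- every other subsegment contributes $1$.

This is well defined by the properties of the markers. It satisfies
$$\omega(Q,P)=\omega(P,Q)^{-1},\qquad \omega(eP,eQ)=e\,\omega(P,Q)\,e^{-1}\quad(e\in E).$$

Let $Z$ be the median of one of our triangles and let $[P,Q]$ be one of its sides. By the choice of the $j_i$, no subsegment with nontrivial contribution has $Z$ in its interior. Hence $\omega(P,Q)=\omega(P,Z)\,\omega(Z,Q)$. Applying this to all three sides gives
$$\omega(o,xo)\,\omega(xo,zo)=\omega(o,zo).$$

For $x\in E$ put $\tilde x=\omega(o,xo)\,x$. For each equation $xy=z$ of our system,
$$\tilde x\tilde y=\omega(o,xo)\,\omega(xo,xyo)\,xy=\tilde z .$$
Thus the $\tilde y_i$ solve (3) in $K$ with coefficients $\tilde g_i$.

The segment $[o,g_io]=[o,w_io]$ is a concatenation of translates of the $\sigma_j$, $j\in J_i$, meeting in turns of weight $0$. Exactly one of its subsegments contributes nontrivially, namely the translate of $\sigma_{j_i}$. So
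$$\tilde g_i=e_i\delta_ie_i^{-1}g_i\quad\text{for some }e_i\in E.$$
Therefore the $\tilde g_i$ freely generate a subgroup $H$ with $K=E*H$. By Lemma 5.1(1), every $\tilde y_i$ lies in $H$.

The retraction $K\to E$ killing the $\delta_i$ sends $\tilde x$ to $x$. Hence every $y_i$ lies in $\langle g_0,\dots,g_k\rangle$. ∎

**Theorem 5.3.** *For each $k$, the relation $\theta\in\langle\phi_1,\dots,\phi_k\rangle$ on $T^{k+1}$ is Diophantine.*

*Proof.* Take the $w_i$ from Proposition 5.2. Put $g_0=w_0$, and $g_i=w_i\phi_i$ for $i\ge1$. We claim that $\theta\in\langle\phi_1,\dots,\phi_k\rangle$ if and only if (3) has a solution in $E$ with $y_0\theta^{-1}\in R_d$. The latter condition is Diophantine, because $E$ and $R_d$ are.

Given such a solution, Proposition 5.2 shows that $\theta=\pi(y_0)\in\langle\phi_1,\dots,\phi_k\rangle$.

Conversely, suppose that $\theta=f(\phi_1,\dots,\phi_k)$ for a word $f$. Map the solution given by Lemma 5.1(2) to $E$ by $\gamma_i\mapsto g_i$. Since $\pi(g_0)=1$, the resulting solution has $\pi(y_0)=\theta$. ∎

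## 6. Proofs of Theorem C and Corollary D

Call a relation on $B$ Diophantine if its image under $q\mapsto\rho_{c,q}$ is Diophantine in $\Gamma$.

By Theorem 5.3, every finitely generated subgroup of $T$ is Diophantine. This applies to the diagonal $\{\tau_{q,q}:q\in B\}$, so the bijection $\lambda_{c,q}\leftrightarrow\rho_{c,q}$ is Diophantine. Consequently:

> Every finitely generated subgroup of $B\times B$ is a Diophantine binary relation on $B$. (4)

**Proposition 6.1.** *Every recursively enumerable set $D\subset B^k$ is Diophantine.*

*Proof.* Take new generators $\zeta,\xi,\eta$ and put $B'=B*\langle\zeta\rangle$. The map $\kappa(\bar q)=q_1\zeta q_2\zeta\cdots q_k\zeta$ from $B^k$ to $B'$ is injective. Define
$$r(\bar q)=[\xi,\ \kappa(\bar q)\,\eta\,\kappa(\bar q)^{-1}],\qquad \Lambda=\langle B',\xi,\eta\mid r(\bar q)=1\ \ (\bar q\in D)\rangle .$$

The group $\Lambda$ is the semidirect product of a right-angled Artin group with $B'$. The Artin generators are $\xi_g=g\xi g^{-1}$ and $\eta_g=g\eta g^{-1}$ for $g\in B'$. The relations are $[\xi_g,\eta_{g\kappa(\bar q)}]=1$ for $\bar q\in D$. Two distinct Artin generators commute only when this is a defining relation. Hence $r(\bar q)=1$ in $\Lambda$ if and only if $\bar q\in D$.

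By Higman's theorem [Hi], a finitely generated group with a recursively enumerable set of relators embeds in a finitely presented group. Embed $\Lambda$ in such a group $\Pi$. After adding generators, we have $\Pi=U/\langle\!\langle\mathcal R\rangle\!\rangle$, where $\mathcal R$ is finite and $U$ is a finitely generated free group whose basis includes the generators of $\Lambda$. In particular $B\le U$.

Mihailova's subgroup [Mi]
$$\Delta=\{(f,f')\in U\times U: f=f'\text{ in }\Pi\}$$
is generated by the pairs $(x,x)$, for $x$ in the basis, together with $\mathcal R\times\{1\}$.

Since $B$ has rank at least $2$, there is an embedding $\mu:U\to B$. Both $(\mu\times\mu)(\Delta)$ and the graph of $\mu|_B$ are finitely generated subgroups of $B\times B$. They are Diophantine by (4). Now
$$\bar q\in D\iff\big(\mu(r(\bar q)),1\big)\in(\mu\times\mu)(\Delta),$$
and $\mu(r(\bar q))$ is a fixed word in $\mu(q_1),\dots,\mu(q_k)$ and constants. So $D$ is Diophantine. ∎

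*Proof of Theorem C.* Diophantine sets are recursively enumerable, because $\Gamma$ is finitely generated with solvable word problem.

For the converse, let $x_1,\dots,x_{n-2}$ be the letters of $B$. Let $Y_0$ consist of $\mathrm{ad}_c$, $\mathrm{ad}_d$ and a finite generating set of $\mathrm{Aut}\langle c,d\rangle$, extended by the identity on $B$. Every element of $\mathrm{Aut}(B)$ commutes with $Y_0$. Put
$$Y=Y_0\cup\{\rho_{c,x_1},\dots,\rho_{c,x_{n-2}}\}.$$

The centraliser of $Y$ in $\Gamma$ is trivial. Indeed, $\langle Y\rangle$ contains $L_d$ and $R_d$. By Proposition 2.2, its centraliser in $\mathrm{Out}(F)$ lies in the centre of $R_d$, which is trivial. A centralising element of $\mathrm{Aut}(F)$ is therefore inner. It commutes with $\mathrm{ad}_c$ and $\mathrm{ad}_d$, so it is trivial too.

It follows that, for $\Phi\in\Gamma$ and $\alpha\in\mathrm{Aut}(B)$,
$$\Phi=\alpha\iff \Phi\text{ commutes with }Y_0\ \text{ and }\ \Phi\rho_{c,x_i}\Phi^{-1}=\rho_{c,\alpha(x_i)}\text{ for all }i. \tag{5}$$

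Let $D\subset\mathrm{Aut}(B)^k$ be recursively enumerable. Then so is
$$D'=\{(\alpha_j(x_i))_{i,j}:(\alpha_1,\dots,\alpha_k)\in D\}\subset B^{(n-2)k},$$
and $D'$ is Diophantine by Proposition 6.1. By (5), a tuple $(\Phi_1,\dots,\Phi_k)\in\Gamma^k$ lies in $D$ exactly when each $\Phi_j$ commutes with $Y_0$ and there is $(q_{ij})\in D'$ with $\Phi_j\rho_{c,x_i}\Phi_j^{-1}=\rho_{c,q_{ij}}$ for all $i,j$. This is a Diophantine condition. ∎

Theorem C gives a second proof that the Diophantine problem in $\Gamma$ is undecidable for $n\ge4$, independent of Matiyasevich's theorem.

*Proof of Corollary D.* Bogopolski [Bo, Theorem A(1)] proved that in an acylindrically hyperbolic group without nontrivial finite normal subgroups, every finite system of equations has the same solution set as a single equation. The groups $\mathrm{Out}(F_n)$ and $\mathrm{Aut}(F_n)$ are acylindrically hyperbolic; see [Os] and [GH] respectively.

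A finite normal subgroup of $\Gamma$ is centralised by a subgroup of finite index. By Proposition 2.2 it lies in the torsion-free group $R_d$, so it is trivial. Thus Bogopolski's theorem applies. For Theorem A we apply it once, to $\Sigma(y,\bar x)$ with $y$ regarded as an unknown. ∎

## References

[Ar] E. Artin, *Theory of braids*, Ann. of Math. 48 (1947).

[BFH] M. Bestvina, M. Feighn, M. Handel, *Solvable subgroups of Out(Fₙ) are virtually abelian*, Geom. Dedicata 104 (2004).

[BMV] O. Bogopolski, A. Martino, E. Ventura, *Orbit decidability and the conjugacy problem for some extensions of groups*, Trans. Amer. Math. Soc. 362 (2010).

[Bo] O. Bogopolski, *On finite systems of equations in acylindrically hyperbolic groups*, arXiv:1903.10906.

[BS] J. R. Büchi, S. Senger, *Definability in the existential theory of concatenation and undecidable extensions of this theory*, Z. Math. Logik Grundlag. Math. 34 (1988).

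[CG] L. Ciobanu, A. Garreta, *Group equations with abelian predicates*, arXiv:2204.13946.

[CGL] L. Ciobanu, R. D. Gray, A. Levine, *The Diophantine Problem with constraints in some free-by-cyclic groups*, arXiv:2610.29831.

[DFMT] F. Dahmani, S. Francaviglia, A. Martino, N. Touikan, *The conjugacy problem for Out(F₃)*, Forum Math. Sigma 13 (2025).

[DG] F. Dahmani, V. Guirardel, *Foliations for solving equations in groups: free, virtually free, and hyperbolic groups*, J. Topol. 3 (2010).

[DKN] V. Disarlo, T. Koberda, J. de la Nuez González, *The model theory of the curve graph*, arXiv:2008.10490.

[GH] A. Genevois, C. Horbez, *Acylindrical hyperbolicity of automorphism groups of infinitely ended groups*, J. Topol. 14 (2021).

[GL] R. D. Gray, A. Levine, *Undecidable Diophantine problems in generalisations of one-relator groups*, arXiv:2605.30535.

[Hi] G. Higman, *Subgroups of finitely presented groups*, Proc. Roy. Soc. London Ser. A 262 (1961).

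[HW] C. Horbez, R. D. Wade, *Commensurations of subgroups of Out(F_N)*, Trans. Amer. Math. Soc. 373 (2020).

[Mak] G. S. Makanin, *Equations in a free group*, Izv. Akad. Nauk SSSR Ser. Mat. 46 (1982).

[Mat] Yu. V. Matiyasevich, *Enumerable sets are Diophantine*, Dokl. Akad. Nauk SSSR 191 (1970).

[Me] Yu. I. Merzlyakov, *Positive formulae on free groups*, Algebra i Logika 5 (1966).

[Mi] K. A. Mihailova, *The occurrence problem for direct products of groups*, Dokl. Akad. Nauk SSSR 119 (1958).

[MT] Z. Mohammadi Khangheshlaghi, K. Tent, *On the model theory of the Free Factor Complex of rank 2*, arXiv:2603.17084.

[Os] D. Osin, *Acylindrically hyperbolic groups*, Trans. Amer. Math. Soc. 368 (2016).

[Ro] J. Robinson, *Definability and decision problems in arithmetic*, J. Symbolic Logic 14 (1949).

[Se] Z. Sela, *Diophantine geometry over groups VIII: Stability*, Ann. of Math. 177 (2013).

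[To] V. Tolstykh, *Set theory is interpretable in the automorphism group of an infinitely generated free group*, J. London Math. Soc. 62 (2000).
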